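\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ii}{\mathtt{i}}
\newcommand{\jj}{\mathtt{j}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ud}{\overline{\dim}_{\mathrm{loc}}}
\newcommand{\ld}{\underline{\dim}_{\mathrm{loc}}}

\title{Ledrappier-Young formulae for nonlinear attractors:\\ the critical regularity}
\author{Claude}
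\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how smooth an iterated function system must be to force its ergodic measures to be exact dimensional: a modulus of continuity for the derivatives suffices if and only if it is H\"older. In particular, there are two strongly separated $C^1$ diffeomorphisms of the plane whose uniform Bernoulli measure is not exact dimensional, and the Eckmann-Ruelle conjecture fails for $C^1$ horseshoes. In the positive direction we prove a Ledrappier-Young formula for all ergodic measures, without separation or domination, both for $C^{1+\alpha}$ maps which need not be invertible and for $C^1$ maps with invertible triangular Jacobians.
\end{abstract}

\section{Exact dimensionality and the regularity of the maps}

Let $X\subseteq\R^d$ be compact and convex with non-empty interior. An iterated function system (IFS) is a finite family $\{S_i\}_{i\in\I}$ of contractions of $X$. Its attractor $F$ is the image of the coding map $\Pi(i_1,i_2,\dots)=\lim_n S_{i_1}\circ\cdots\circ S_{i_n}(x)$. We call $\mu=m\circ\Pi^{-1}$ ergodic if $m$ is an ergodic shift-invariant probability measure, and Bernoulli if $m$ is moreover a product measure.

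The lower and upper local dimensions of $\mu$ are
\[
\ld(x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},\qquad \ud(x)=\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
\]
When both agree almost everywhere with a single constant $\dim\mu$, the measure is exact dimensional. An expression for $\dim\mu$ in terms of Lyapunov exponents and conditional entropies is called a Ledrappier-Young formula, after \cite{ly}.

Feng and Hu \cite{fh} proved that ergodic measures are exact dimensional for conformal $C^1$ systems and for their direct products. The affine case was settled by Feng \cite{feng}, following B\'ar\'any and K\"aenm\"aki \cite{bk}. Jurga and Lee \cite{jl} treated a nonlinear, non-conformal family: planar $C^{1+\alpha}$ systems with triangular Jacobians, under strong separation and domination, for quasi-Bernoulli measures. Li, Pan, Tong and Xu \cite{lptx} computed the dimension of Bernoulli measures for separated, dominated and weakly irreducible planar $C^{1+\alpha}$ systems. Recently Brown and Rodriguez Hertz \cite{brh}, as part of a theory of stationary and projected measures of skew products, proved exact dimensionality of the stationary measures of arbitrary systems of contracting $C^{1+\alpha}$ diffeomorphisms.

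Less is known below $C^{1+\alpha}$. Tong \cite{tong} established the Ledrappier-Young formula, and the exact dimensionality of hyperbolic measures, for a $C^1$ diffeomorphism whose Oseledets splitting is dominated. On the other side, Baker, Banaji, Feng, Lai and Xiong \cite[Theorem 1.6]{bbflx} found a bi-Lipschitz IFS on the line with a Bernoulli measure that is not exact dimensional; see also the earlier H\"older examples of Pesin and Weiss \cite{pw}. By \cite{fh} this cannot happen for $C^1$ diffeomorphisms of the line. The critical regularity is discussed in \cite{brh}, and as far as we know the general $C^1$ case has remained open.

Here we locate the critical regularity. We show that exact dimensionality fails for $C^1$ systems, and indeed for every modulus of continuity of the derivative that is not H\"older. We also prove a Ledrappier-Young formula which removes from the theorem of \cite{jl} the quasi-Bernoulli, separation, domination and H\"older assumptions, and which in the H\"older case allows singular derivatives. In view of \cite{brh} we claim no novelty for the special case of $C^{1+\alpha}$ diffeomorphisms. The results are stated in \S2, and \S3 collects the known tools that we use. The proofs are in \S4. Our entropy estimate uses a comparison of conditional probabilities that was brought into Ledrappier-Young theory by Tong \cite{tong}. Our examples exploit a lack of domination, in the tradition of Pugh \cite{pugh}, Ma\~n\'e and Bochi \cite{bochi}, and Bocker and Viana \cite{bv}.

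\section{Setting and statement of results}

A \emph{modulus} is a continuous, non-decreasing, concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. It is \emph{H\"older} if $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$.

\begin{defn}
A $C^1$ IFS consists of finitely many $C^1$ maps $S_i:X\to X$ with $\|D_xS_i\|\le\rho$ for some $\rho\in(0,1)$. The maps need not be injective. The IFS is $C^{1,\omega}$ if $\|D_xS_i-D_yS_i\|=O(\omega(|x-y|))$. It satisfies the strong separation condition (SSC) if the sets $S_i(F)$ are pairwise disjoint.
\end{defn}

Fix an ergodic measure $m$. Passing to the natural extension, we regard it as a measure on $\Sigma=\I^\Z$, with left shift $\sigma$. The point $\Pi\ii$ depends only on $i_1,i_2,\dots$, and we call $\ii^-=(i_n)_{n\le0}$ the past of $\ii$. We write $\ii|n=i_1\dots i_n$, $S_{\ii|n}=S_{i_1}\circ\cdots\circ S_{i_n}$, and $[w]$ for the cylinder of a word $w$. For $y\in F$ put
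\[
S^n_\ii=S_{i_{-n+1}}\circ\cdots\circ S_{i_0},\qquad \Delta_n(\ii,y)=|S^n_\ii(y)-S^n_\ii(\Pi\ii)|.
\]
Thus $S^n_\ii(\Pi\ii)=\Pi\sigma^{-n}\ii$ and $S^n_{\sigma^n\ii}=S_{\ii|n}$. Unlike \cite{jl}, we take exponents and entropies to be non-negative.

\begin{defn}[Lyapunov exponents]
Let $\alpha_j$ denote the $j$th singular value. The Lyapunov exponents are the almost sure limits of $-\frac1n\log\alpha_j(D_{\Pi\ii}S^n_\ii)$, which lie in $(0,\infty]$. We denote the distinct finite ones by $\chi_1<\dots<\chi_s$, and set $\chi_0=0$ and $\chi_{s+1}=\infty$.
\end{defn}

For $0\le r\le s$ the $r$th strong stable set is
\[
W_r(\ii)=\Big\{y\in F:\ \limsup_{n\to\infty}\frac1n\log\Delta_n(\ii,y)<-\chi_r\Big\}.
\]
Under the hypotheses of Theorem \ref{main} it is almost surely compact and depends measurably on $\ii$ (Lemma \ref{stable}).

\begin{defn}[Entropies]
Let $\cP$ be the partition of $\Sigma$ according to $i_1$, and let $\cF_r$ be the $\sigma$-algebra generated by $\ii\mapsto(\ii^-,W_r(\ii))$. We set $h_r=H_m(\cP\mid\cF_r)$.
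\end{defn}

Since $W_0(\ii)=F$, the number $h_0$ is the entropy $h$ of $m$. Let $\mu^q_\ii$ be the image under $\Pi$ of the conditional measure of $m$ at $\ii$ given $\cF_q$. Our first result is the following.

\begin{thm}\label{main}
Let $\mu$ be an ergodic measure for a $C^1$ IFS which satisfies one of the following conditions.
\begin{enumerate}
\item[\textup{(H)}] The derivatives $DS_i$ are H\"older continuous.
\item[\textup{(T)}] The matrices $D_xS_i$, $x\in X$, are block lower triangular with fixed block sizes. Each diagonal block is invertible for $x\in F$ and has a single Lyapunov exponent. (The last requirement is automatic for blocks of size one.)
\end{enumerate}
Then $\mu$ is exact dimensional and
\[
\dim\mu=\sum_{r=1}^s\frac{h_{r-1}-h_r}{\chi_r}.
\]
Moreover, for $0\le q\le s$ and almost every $\ii$, the measure $\mu^q_\ii$ is exact dimensional with dimension $\sum_{r=q+1}^s(h_{r-1}-h_r)/\chi_r$.
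\end{thm}

Let $\pi$ be the projection onto the first coordinate. The next corollary contains the main theorem of \cite{jl}.

\begin{cor}\label{planar}
Let $S_i(x,y)=(f_i(x),g_i(x,y))$ be a $C^1$ IFS on $[0,1]^2$ such that $f_i'$ and $\partial_yg_i$ do not vanish. Then every ergodic measure $\mu$ is exact dimensional. If the exponents $\chi_f,\chi_g$ of the two diagonal entries satisfy $\chi_f\le\chi_g$, then
\[
\dim\mu=\frac{h-h_*}{\chi_g}+\frac{\chi_g-\chi_f}{\chi_g}\dim\pi(\mu),
\]
where $h_*=H_m(\cP\mid\ii^-,\Pi\ii)$. Under the SSC, $h_*=0$.
\end{cor}

Our second result shows that (H) cannot be relaxed.

\begin{thm}\label{examples}
Each of the following occurs for a $C^{1,\omega}$ IFS $\{S_0,S_1\}$ with $S_0(X)\cap S_1(X)=\emptyset$.
\begin{enumerate}[(i)]
\item Let $\omega$ be any modulus which is not H\"older. The maps can be taken to be diffeomorphisms of $\R^2$, and $m$ to be mixing, with $h>0$, $\chi_1<\chi_2$ and
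\begin{equation}\label{osc}
\ld(x)=\frac h{\chi_2}<\frac h{\chi_1}=\ud(x)\quad\text{for $\mu$-almost every }x.
\end{equation}
\item Let $\omega(t)\asymp|\log t|^{-\gamma}$ near $0$, for any $\gamma\ge1$. Then the conclusion of (i) holds with $m$ the $(\frac12,\frac12)$ Bernoulli measure.
\item Let $\omega$ be any modulus which is not H\"older. If critical points are allowed, one can take $d=1$ and $m$ the $(\frac12,\frac12)$ Bernoulli measure, with $0=\ld(x)<\ud(x)$ almost everywhere.
\end{enumerate}
\end{thm}

In (i) and (ii) each $DS_i$ is a constant diagonal matrix on $F$, so in (T) triangularity on $F$ alone is not enough. Part (iii) shows that invertibility cannot be dropped from (T). Combining the two theorems gives a characterisation.

\begin{cor}
For a modulus $\omega$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\omega$ is H\"older.
\item Every ergodic measure of every $C^{1,\omega}$ IFS is exact dimensional.
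\item Every Bernoulli measure of every $C^{1,\omega}$ IFS is exact dimensional.
\item Every ergodic measure of every $C^{1,\omega}$ IFS of two planar diffeomorphisms with the SSC is exact dimensional.
\end{enumerate}
\end{cor}

We do not determine the threshold when Bernoulli measures and diffeomorphisms are both required. There we only know that H\"older moduli suffice and that powers of the logarithm do not.

Barreira, Pesin and Schmeling \cite{bps} proved the Eckmann-Ruelle conjecture that ergodic hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms are exact dimensional. Our last result shows that this fails in class $C^1$, so the domination hypothesis in Tong's $C^1$ version \cite{tong} cannot be omitted.

\begin{cor}\label{horseshoe}
There is a compactly supported $C^1$ diffeomorphism of $\R^3$ with a uniformly hyperbolic horseshoe whose measure of maximal entropy is not exact dimensional.
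\end{cor}

\section{Preliminaries}

Given $\ii$, let $A_n$ be the Jacobian of $S_{i_{-n+1}}$ at $\Pi\sigma^{-n+1}\ii$ and put $A_{n,j}=A_n\cdots A_{j+1}$. Then $A_{n,0}=D_{\Pi\ii}S^n_\ii$ is a bounded cocycle of possibly singular matrices over $\sigma^{-1}$. We use the Oseledets theorem for such cocycles \cite{flq}, with the tempered bounds of \cite[Theorem 2]{df}. (If $r=s$ and all exponents are finite, apply these results after adding a zero row and column.)

\begin{lma}[\cite{flq,df}]\label{oseledets}
Let $\chi_r<\lambda_-<\lambda_+<\chi_{r+1}$ and $\eps>0$. For almost every $\ii$ there are $C>0$ and splittings $\R^d=E_n\oplus V_n$, $n\ge0$, such that $A_n$ maps $E_{n-1}$ bijectively onto $E_n$ and $V_{n-1}$ into $V_n$, and for $0\le j\le n$, $v\in E_j$ and $v'\in V_j$,
\begin{gather*}
|v|\le Ce^{\eps j}e^{\lambda_-(n-j)}|A_{n,j}v|,\qquad |A_{n,j}v'|\le Ce^{\eps j}e^{-\lambda_+(n-j)}|v'|,\\
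|v|+|v'|\le Ce^{\eps j}|v+v'|.
\end{gather*}
\end{lma}

For $t\in\N$ let $D_t(x)$ be the cube containing $x$ in the half-open grid of side $e^{-t}$. For any probability measure $\nu$ on $\R^d$ we have $\int\nu(B(x,e^{-t}))/\nu(D_t(x))\,d\nu\le3^d$. By the Borel-Cantelli lemma, for $\nu$-almost every $x$ and all large $t$,
\begin{equation}\label{cubes}
t^{-2}\nu(B(x,e^{-t}))\le\nu(D_t(x))\le\nu(B(x,\sqrt d\,e^{-t})).
\end{equation}
So local dimensions may be computed with cubes. Let $\cD_t$ be the partition of $\Sigma$ according to $D_t(\Pi\ii)$.

For a finite partition $\cA$ and a $\sigma$-algebra $\cG$, let $I(\cA\mid\cG)=-\sum_{A\in\cA}\mathbf 1_A\log m(A\mid\cG)$ be the conditional information. It is non-negative and obeys the chain rule
\[
I(\cA\vee\cA'\mid\cG)=I(\cA\mid\cG)+I(\cA'\mid\cA\vee\cG).
\]
The following comparison is classical in information theory (compare \cite{ac}). Estimates involving $o(t)$ are always meant pointwise almost everywhere.

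\begin{lma}\label{compare}
Let $\cA_t$ be finite partitions and $\cG_t$ be $\sigma$-algebras. Let $g_{t,A}\ge0$ be $\cG_t$-measurable with $\sum_{A\in\cA_t}g_{t,A}\le1$, and put $g_t=\sum_A\mathbf 1_Ag_{t,A}$. Then almost surely
\[
I(\cA_t\mid\cG_t)\le-\log g_t+2\log t\quad\text{for all large }t.
\]
In particular:
\begin{enumerate}[(a)]
\item $I(\cA_t\mid\cG_t)\le I(\cA_t\mid\cG_t')+o(t)$ if $\cG_t'\subseteq\cG_t$;
\item $I(\cA_t\mid\cG_t)\le\log\#\cA_t+o(t)$;
\item $I(\cD_t\mid\cG_t)=o(t)$ if $\Pi\ii$ lies in a $\cG_t$-measurable compact set $Y_t(\ii)$ which almost surely has diameter at most $e^{-t}$ for all large $t$.
\end{enumerate}
\end{lma}

\begin{proof}
Conditioning on $\cG_t$ gives $\int g_te^{I(\cA_t\mid\cG_t)}dm\le1$. Now apply Markov's inequality and the Borel-Cantelli lemma. For (a) take $g_{t,A}=m(A\mid\cG_t')$, for (b) take equal weights, and for (c) take equal weights on the cubes whose closures meet $Y_t$.
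\end{proof}

Finally we recall Whitney's extension theorem for a general modulus.

\begin{lma}[\cite{glaeser}, {\cite[Chapter VI]{stein}}]\label{whitney}
Let $Y\subseteq\R^d$ be compact. Suppose that $\Psi:Y\to\R^d$ and $L:Y\to\R^{d\times d}$ are bounded by $\tau$ and that for $x,y\in Y$,
\[
\|L(x)-L(y)\|\le\tau\omega(|x-y|),\qquad|\Psi(y)-\Psi(x)-L(x)(y-x)|\le\tau|x-y|\,\omega(|x-y|).
\]
Then $\Psi$ has a $C^{1,\omega}$ extension to $\R^d$ with $D\Psi=L$ on $Y$ and $\|\Psi\|_{C^1}\le C\tau$, where $C$ depends only on $d$ and $\omega$.
\end{lma}

\section{Proofs}

\subsection{The Ledrappier-Young formula}

Throughout this subsection we assume (H) or (T). The key lemma says that two orbits which are unusually close at one late time have been converging quickly from the start. It is the only step in the proof of Theorem \ref{main} that uses these hypotheses. We prove it by the Lyapunov-Perron method; under (H) it is close to the estimates of Ruelle \cite{ruelle}.

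\begin{lma}\label{key}
Let $\chi_r<\lambda\le\lambda'<\chi_{r+1}$. There are $c\in(0,1)$ and an almost everywhere finite Borel function $K$ on $\Sigma$ such that for all $y\in F$ and $N\ge0$,
\[
\Delta_N(\ii,y)\le e^{-\lambda N}\quad\Longrightarrow\quad\Delta_n(\ii,y)\le K(\ii)e^{-\lambda'n}\ \text{ for }0\le n\le cN.
\]
\end{lma}

\begin{proof}
Choose $\lambda_-\in(\chi_r,\lambda)$ and $\lambda_+\in(\lambda',\chi_{r+1})$. Put $\delta=(\lambda-\lambda_-)/2$ and $c=\delta/(\lambda_+-\lambda_-)$. The smallest admissible $K$ is a countable supremum of upper semicontinuous functions, so it is Borel. We must show that it is finite at a typical $\ii$.

Let $v_n=S^n_\ii(y)-S^n_\ii(\Pi\ii)$ and suppose that $|v_N|\le e^{-\lambda N}$. We have $v_n=\tilde A_nv_{n-1}$, where $\tilde A_n$ is the average of $DS_{i_{-n+1}}$ over the segment from $S^{n-1}_\ii(\Pi\ii)$ to $S^{n-1}_\ii(y)$. Since $|v_n|\le\rho^n\diam X$, there are $\eta_n\to0$, independent of $y$, with $\|\tilde A_n-A_n\|\le\eta_n$. Under (H) we may take $\eta_n$ to decay exponentially. Fix $\eps>0$ with
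\[
2\eps\le\delta,\qquad\chi_r+d\eps<\lambda_-,\qquad\lambda'+d\eps\le\lambda_+,
\]
and, under (H), with $\sum e^{2\eps n}\eta_n<\infty$. The weights $w_n=e^{-\lambda_+n}+e^{-\lambda_-n-\delta N}$ satisfy
\begin{equation}\label{weights}
\begin{gathered}
e^{-\lambda_+(n-j)}w_j\le w_n\quad(j\le n),\qquad e^{\lambda_-(j-n)}w_j\le w_n\quad(j\ge n),\\
e^{2\eps N}e^{\lambda_-(N-n)}|v_N|\le w_n.
\end{gathered}
\end{equation}
Also $w_n\le2e^{-\lambda_+n}$ for $n\le cN$. It therefore suffices to find $n_0$ and $C$, independent of $y$ and $N$, such that
\begin{equation}\label{goal}
|v_n|\le Ce^{d\eps n}w_n\quad\text{for }n_0\le n\le N.
\end{equation}

\emph{Case (H).} Write $v_n=A_nv_{n-1}+z_n$ and $\Theta=\max_{n_0\le n\le N}|v_n|/w_n$. Then $|z_j|\le e^{\lambda_+}\eta_j\Theta w_j$ for $n_0<j\le N$. Solve for the $V_n$-component of $v_n$ forwards from time $n_0$, and for the $E_n$-component backwards from time $N$. With $C$ as in Lemma \ref{oseledets}, this gives
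\begin{align*}
C^{-2}|v_n|\le{}&e^{2\eps n_0}e^{-\lambda_+(n-n_0)}|v_{n_0}|+\sum_{j=n_0+1}^ne^{2\eps j}e^{-\lambda_+(n-j)}|z_j|\\
&+e^{2\eps N}e^{\lambda_-(N-n)}|v_N|+\sum_{j=n+1}^Ne^{2\eps j}e^{\lambda_-(j-n)}|z_j|.
\end{align*}
By \eqref{weights},
\[
\Theta\le C^2\big(e^{(2\eps+\lambda_+)n_0}\diam X+1\big)+\Theta\,C^2e^{\lambda_+}\sum_{j>n_0}e^{2\eps j}\eta_j.
\]
For large $n_0$ the last term is at most $\Theta/2$, and \eqref{goal} follows.

\emph{Case (T).} Let $B_n$ and $\tilde B_n$ be the $l$th diagonal blocks of $A_n$ and $\tilde A_n$, and form $B_{n,j}$ and $\tilde B_{n,j}$ as before. The exponent $\chi$ of this block is one of $\chi_1,\dots,\chi_s$, since the spectrum of a block triangular cocycle is the union of the spectra of its diagonal blocks. We claim that for suitable $n_0$ and $C$,
\begin{equation}\label{blocks}
\|\tilde B_{n,j}^{\pm1}\|\le Ce^{\eps n}e^{\mp\chi(n-j)}\quad\text{for }n_0\le j\le n.
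\end{equation}
By Kingman's theorem we can fix $L$ with $\frac1L\int\log\|B_{L,0}^{\pm1}\|\,dm<\mp\chi+\eps/4$. The $B_n$ lie in a compact set of invertible matrices. So if $n_0$ is large, the matrices $\tilde B_n^{\pm1}$ with $n>n_0$ are uniformly bounded, and $\|\tilde B_{k+L,k}^{\pm1}\|\le e^{\eps/4}\|B_{k+L,k}^{\pm1}\|$ for $k\ge n_0$. Cut $\tilde B_{n,j}$ into products of length $L$, with shorter end pieces, in each of the $L$ possible ways, and average. We obtain
\[
\log\|\tilde B_{n,j}^{\pm1}\|\le O(L)+\frac1L\sum_{k=j}^{n-1}\Big(\log\|B_{k+L,k}^{\pm1}\|+\frac\eps4\Big).
\]
By Birkhoff's theorem, applied at times $j$ and $n$, this is at most $O(1)+(\mp\chi+\eps/2)(n-j)+\eps n/2$. This proves \eqref{blocks}.

We now show by induction on $l$ that the $l$th block of $v_n$ satisfies $|v^l_n|\le Ce^{l\eps n}w_n$ for $n_0\le n\le N$, letting $C$ grow from line to line. By triangularity and the inductive hypothesis, $v^l_n=\tilde B_nv^l_{n-1}+z_n$ with $|z_n|\le Ce^{(l-1)\eps n}w_n$; when $l=1$ we have $z_n=0$. If $\chi\ge\chi_{r+1}$, solving forwards gives
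\[
|v^l_n|\le Ce^{\eps n}\Big(e^{-\chi n}+\sum_{j=n_0+1}^ne^{-\chi(n-j)}e^{(l-1)\eps j}w_j\Big).
\]
If $\chi\le\chi_r$, solving backwards gives
\[
|v^l_n|\le Ce^{\eps N}e^{\chi(N-n)}|v_N|+C\sum_{j=n+1}^Ne^{\chi(j-n)}e^{l\eps j}w_j.
\]
In the first case $\chi>\lambda_+$, and in the second $\chi+l\eps<\lambda_-$. In both cases \eqref{weights} and a geometric series give $|v^l_n|\le Ce^{l\eps n}w_n$. There are at most $d$ blocks, so \eqref{goal} follows.
\end{proof}

We next deduce the properties of the strong stable sets that we need. Let $\cP_k^l$ be the partition according to $i_{k+1},\dots,i_l$.

\begin{lma}\label{stable}
Let $\lambda\in(\chi_r,\chi_{r+1})$ and let $K$ be given by Lemma \ref{key} with $\lambda'=\lambda$. Almost surely
\begin{equation}\label{W}
W_r(\ii)=\{y\in F:\Delta_n(\ii,y)\le K(\ii)e^{-\lambda n}\text{ for all }n\ge0\},
\end{equation}
and $W_r$ is a Borel map into the compact subsets of $F$. Modulo null sets, $\cF_0\subseteq\dots\subseteq\cF_s$ and $\cF_r\vee\cP_0^k=\sigma^{-k}\cF_r$. Consequently
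\begin{equation}\label{birk}
I(\cP_k^l\mid\cF_r\vee\cP_0^k)=\sum_{n=k}^{l-1}I(\cP\mid\cF_r)\circ\sigma^n.
\end{equation}
\end{lma}

\begin{proof}
Let $y\in W_r(\ii)$. For some rational $\lambda_0\in(\chi_r,\lambda)$ we have $\Delta_N\le e^{-\lambda_0N}$ for all large $N$. Apply Lemma \ref{key} to $\lambda_0$ and a rational $\lambda_1\in(\lambda,\chi_{r+1})$, and let $N\to\infty$. This gives $\Delta_n=O(e^{-\lambda_1n})$, so $\Delta_N\le e^{-\lambda N}$ for all large $N$. A second application shows that $y$ lies in the right side of \eqref{W}. The reverse inclusion is clear.

For compact $Y\subseteq F$, the set of pairs $(\ii,K)$ such that some $y\in Y$ satisfies $\Delta_n(\ii,y)\le Ke^{-\lambda n}$ for all $n$ is closed. Hence $W_r$ is Borel on an invariant Borel set of full measure, to which we restrict from now on. There $\cF_r$ is countably generated, and $\ii,\jj$ lie in the same atom exactly when
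\[
\ii^-=\jj^-\quad\text{and}\quad\limsup_{n\to\infty}\frac1n\log|\Pi\sigma^{-n}\ii-\Pi\sigma^{-n}\jj|<-\chi_r.
\]
The second condition is shift-invariant and becomes stronger as $r$ grows. A countably generated $\sigma$-algebra of Borel sets is determined by its atoms, so the relations between the $\sigma$-algebras follow. The chain rule then gives \eqref{birk}.
\end{proof}

From now on let $\cG$ be either $\cF_q$ or the trivial $\sigma$-algebra; in the latter case put $q=0$. The following lemma computes how much information remains in a block of symbols once $\Pi\ii$ is known to within $e^{-t}$.

\begin{lma}\label{block}
Let $0\le r\le s$ and $1/\chi_{r+1}<a<b<1/\chi_r$. Put $k=\lfloor at\rfloor$, $l=\lfloor bt\rfloor$ and $\bar r=\max\{q,r\}$. Then
\[
I(\cP_k^l\mid\cP_0^k\vee\cD_t\vee\cG)=(b-a)h_{\bar r}\,t+o(t).
\]
\end{lma}

\begin{proof}
We begin with the lower bound. Let $\cH_t=\cF_{\bar r}\vee\cP_0^k=\sigma^{-k}\cF_{\bar r}$, and choose $\lambda\in(\chi_{\bar r},\chi_{\bar r+1})$ with $a\lambda>1$. The compact sets $Y_n=S_{\ii|n}(W_{\bar r}(\sigma^n\ii))$ contain $\Pi\ii$ and decrease with $n$, and $Y_k$ is $\cH_t$-measurable. By \eqref{W}, $\diam Y_n\le2K(\sigma^n\ii)e^{-\lambda n}$. Fix a set of positive measure on which $K$ is bounded. By Birkhoff's theorem, the last visit of $\sigma^n\ii$ to this set before time $k$ occurs at time $k-o(k)$. So $\diam Y_k\le e^{-t}$ for large $t$, and $I(\cD_t\mid\cH_t)=o(t)$ by Lemma \ref{compare}(c). Using Lemma \ref{compare}(a), the chain rule, \eqref{birk} and Birkhoff's theorem,
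\begin{align*}
I(\cP_k^l\mid\cP_0^k\vee\cD_t\vee\cG)&\ge I(\cP_k^l\mid\cD_t\vee\cH_t)-o(t)\\
&\ge I(\cP_k^l\mid\cH_t)-I(\cD_t\mid\cH_t)-o(t)=(b-a)h_{\bar r}\,t-o(t).
\end{align*}

We turn to the upper bound. If $q>r$ it follows by dropping $\cD_t$, using Lemma \ref{compare}(a) and \eqref{birk}. So suppose that $\bar r=r$. Choose $\lambda\in(\chi_r,\chi_{r+1})$, now with $b\lambda<1$, and let $K$ be given by Lemma \ref{key} with $\lambda'=\lambda$. For $\eps\in(0,1)$ define an $\cF_r$-measurable probability vector $P=(P_j)_{j\in\I}$ by
\[
P_j=(1-\eps)\,m([j]\mid\cF_r)+\eps/|\I|.
\]
By Lusin's theorem there is a compact set $\Lambda$ with $m(\Lambda^c)\log(|\I|/\eps)\le\eps$ on which $P$ is continuous and $K$ is bounded by some $K_*$.

We claim that the following holds for all large $n$. If $\ii,\jj\in\Lambda$ agree in the coordinates $-n+1,\dots,0$ and $\Delta_n(\ii,\Pi\jj)\le e^{-\lambda n}$, then
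\begin{equation}\label{close}
P_j(\jj)\ge e^{-\eps}P_j(\ii)\quad\text{for all }j\in\I.
\end{equation}
Otherwise a sequence of counterexamples with $n\to\infty$ accumulates at a pair $\ii,\jj\in\Lambda$ with $\ii^-=\jj^-$ and $P(\ii)\ne P(\jj)$. By Lemma \ref{key} and continuity, this pair satisfies $\Delta_n(\ii,\Pi\jj)\le K_*e^{-\lambda n}$ for every $n$. So $\ii$ and $\jj$ lie in the same atom of $\cF_r$, a contradiction.

For $k\le n<l$ define a probability vector $Q^n$, constant on the atoms of $\cP_0^n\vee\cD_t$, as follows. If an atom meets $\sigma^{-n}\Lambda$, pick $\jj$ in the intersection and let $Q^n=P(\sigma^n\jj)$ on that atom. Otherwise let $Q^n$ be uniform there. If $\ii$ lies in the same atom as $\jj$ and $t$ is large, then
\[
\Delta_n(\sigma^n\ii,\Pi\sigma^n\jj)=|\Pi\ii-\Pi\jj|\le\sqrt d\,e^{-t}\le e^{-\lambda n}.
\]
Hence \eqref{close} gives $Q^n_j(\ii)\ge e^{-\eps}P_j(\sigma^n\ii)$ whenever $\sigma^n\ii\in\Lambda$. In all cases $Q^n_j\ge\eps/|\I|$.

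On each atom of $\cP_0^k\vee\cD_t$, the product $g_t(\ii)=\prod_{n=k}^{l-1}Q^n_{i_{n+1}}(\ii)$ is a function of the word $i_{k+1}\dots i_l$, and its sum over these words is at most $1$. Lemma \ref{compare} now yields
\[
I(\cP_k^l\mid\cP_0^k\vee\cD_t\vee\cG)\le\sum_{n=k}^{l-1}\psi\circ\sigma^n+o(t),\qquad\psi(\ii)=-\log P_{i_1}(\ii)+\eps+\mathbf 1_{\Lambda^c}(\ii)\log\frac{|\I|}\eps.
\]
Since $\int\psi\,dm\le h_r-\log(1-\eps)+2\eps$, we conclude by applying Birkhoff's theorem and letting $\eps\to0$.
\end{proof}

It remains to add up the blocks.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T>1/\log(1/\rho)\ge1/\chi_1$ and put $N=\lfloor Tt\rfloor$. By the chain rule,
\[
I(\cD_t\mid\cG)=I(\cP_0^N\mid\cG)+I(\cD_t\mid\cP_0^N\vee\cG)-I(\cP_0^N\mid\cD_t\vee\cG).
\]
The first term is $Th_qt+o(t)$, by \eqref{birk} or, for trivial $\cG$, by the Shannon-McMillan-Breiman theorem. The second is $o(t)$, by Lemma \ref{compare}(c) applied to $S_{\ii|N}(F)$.

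For the third, cut $[0,T]$ into intervals of length at most $\eps$ around the points $0,1/\chi_s,\dots,1/\chi_1$ and the complementary intervals, and expand by the chain rule accordingly. By Lemma \ref{compare}(b) the short intervals contribute at most $(s+1)\eps t\log|\I|+o(t)$. Lemma \ref{block} applies to the others. Letting $\eps\to0$, we find that almost surely
\[
\lim_{t\to\infty}\frac1tI(\cD_t\mid\cG)=\sum_{r=q+1}^s(h_q-h_r)\Big(\frac1{\chi_r}-\frac1{\chi_{r+1}}\Big)=\sum_{r=q+1}^s\frac{h_{r-1}-h_r}{\chi_r}.
\]
Now $I(\cD_t\mid\cG)(\ii)$ equals $-\log\mu(D_t(\Pi\ii))$ when $\cG$ is trivial, and $-\log\mu^q_\ii(D_t(\Pi\ii))$ when $\cG=\cF_q$. Both assertions follow from \eqref{cubes}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{planar}]
Condition (T) holds for $\{S_i\}$ and for $\{f_i\}$, so $\mu$ and $\pi(\mu)$ are exact dimensional. Suppose that $\chi_f\le\chi_g$, and use the notation of Lemma \ref{key}. The diagonal entries of $\tilde A_n$ never vanish, so \eqref{blocks} shows the following. If $v_0^1\ne0$ then $|v_n^1|=e^{-\chi_fn+o(n)}$, and if $v_0^1=0\ne v_0^2$ then $|v_n|=e^{-\chi_gn+o(n)}$. Thus $W_s(\ii)=\{\Pi\ii\}$ and $h_s=h_*$, which settles the case $\chi_f=\chi_g$.

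If $\chi_f<\chi_g$, then also $W_1(\ii)=F\cap\pi^{-1}(\pi\Pi\ii)$, so $h_1=H_m(\cP\mid\ii^-,\pi\Pi\ii)$. Theorem \ref{main}, applied to the two systems, gives
\[
\dim\pi(\mu)=\frac{h-h_1}{\chi_f},\qquad\dim\mu=\frac{h-h_1}{\chi_f}+\frac{h_1-h_*}{\chi_g}.
\]
Eliminating $h_1$ gives the formula. Under the SSC the point $\Pi\ii$ determines $i_1$, so $h_*=0$.
\end{proof}

\subsection{The examples}

Now let $\I=\{0,1\}$, $d\in\{1,2\}$ and $X=[-1,2]^d$. We write $\|\cdot\|$ for the maximum norm of a vector, $\mathbf e=(1,\dots,1)$, and $|w|$ for the length of a word. We build the attractor first, by prescribing the displacement $u(w)$ between the two halves of each cylinder. The next lemma then supplies the maps.

\begin{lma}\label{realise}
Let $\tau>0$ be sufficiently small in terms of $\omega$. Let $B_0,B_1$ be diagonal matrices with entries in $[0,\frac1{10}]$, and let $a_0,a_1:\I^\N\to[0,\tau]$. Suppose that vectors $u(w)\ne0$, with $u(\emptyset)=\mathbf e$, satisfy
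\begin{align}
\|u(wj)\|&\le\tfrac14\|u(w)\|,\label{U1}\\
\|u(iw)-B_iu(w)-a_i(\ii)u(w)\|&\le\tau\,\omega(\|u(w)\|)\,\|u(w)\|\label{U2}
\end{align}
for all words $w$, all $i,j\in\I$ and all $\ii\in[w]$. Then there is a $C^{1,\omega}$ IFS
\[
S_i(x)=B_ix+i\mathbf e+\Psi_i(x),\qquad\|\Psi_i\|_{C^1(\R^d)}=O(\tau),
\]
with $S_0(X)\cap S_1(X)=\emptyset$ and $D_{\Pi\ii}S_i=B_i+a_i(\ii)\mathrm{Id}$. For every ergodic $m$ and almost every $\ii$, writing $r_n=\|u(\ii|n)\|$,
\begin{equation}\label{dims}
\ld(\Pi\ii)=\liminf_{n\to\infty}\frac{hn}{-\log r_n},\qquad\ud(\Pi\ii)=\limsup_{n\to\infty}\frac{hn}{-\log r_n}.
\end{equation}
\end{lma}

\begin{proof}
Put $\Phi(\ii)=\sum_{n\ge0}i_{n+1}u(\ii|n)$. Let $\ii\ne\jj$ have longest common prefix $w$, and put $r=\|u(w)\|$. By \eqref{U1},
\begin{equation}\label{ultra}
r/3\le\|\Phi(\ii)-\Phi(\jj)\|\le5r/3.
\end{equation}
So $\Phi$ is a continuous injection, and on its image we may define
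\[
\Psi_i(\Phi(\ii))=\Phi(i\ii)-i\mathbf e-B_i\Phi(\ii)=\sum_{n\ge0}i_{n+1}\big(u(i(\ii|n))-B_iu(\ii|n)\big).
\]
This is $O(\tau)$. Applying \eqref{U2} to $\ii,\jj\in[w]$ gives $|a_i(\ii)-a_i(\jj)|\le2\tau\omega(r)$. In the series for
\[
\Psi_i(\Phi(\jj))-\Psi_i(\Phi(\ii))-a_i(\ii)(\Phi(\jj)-\Phi(\ii))
\]
the terms with $n<|w|$ cancel. By this bound, \eqref{U1} and \eqref{U2}, the others sum to $O(\tau r\omega(r))$. In view of \eqref{ultra} and $\omega(3t)\le3\omega(t)$, Lemma \ref{whitney} extends $\Psi_i$ to $\R^d$. For small $\tau$ the maps $S_i$ are contractions sending $X$ into the disjoint cubes $i\mathbf e+[-\frac13,\frac13]^d$. Since $S_i(\Phi(\ii))=\Phi(i\ii)$, we have $\Pi=\Phi$.

By \eqref{ultra},
\[
\mu(B(\Pi\ii,r_n/4))\le m([\ii|n])\le\mu(B(\Pi\ii,3r_n)),
\]
and $m([\ii|n])=e^{-hn+o(n)}$ almost surely. The radii $3r_n$ and $r_n/4$ give the upper bound on $\ld$ and the lower bound on $\ud$ in \eqref{dims}. The other two bounds follow by placing an arbitrary radius in an interval $(r_{n+1}/4,r_n/4]$ or $[3r_{n+1},3r_n)$ respectively.
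\end{proof}

In the planar examples we only ever alter a coordinate of $u(w)$ while it is negligible compared with the other. Within certain windows of word lengths, the second coordinate is kept above a tiny threshold until a long run of $1$s makes it dominant. After that the first coordinate is held below it until the window ends. The vector then contracts at rate $\chi_2$ inside the windows and at rate $\chi_1$ between them.

To make this precise, fix $\kappa\ge1$ and put
\[
\xi(0)=-2\kappa,\qquad\xi(1)=\kappa,\qquad\theta=e^{-3\kappa}/4,\qquad B_i=\theta\operatorname{diag}(1,e^{\xi(i)}).
\]
Let $Z(w)$ be the sum of $\xi$ over the letters of $w$. Let $M_0=0$, and for $k\ge1$ let $\ell_k,N_k,M_k$ be positive integers with
\begin{equation}\label{params}
12M_{k-1}\le\ell_k\le N_k\le M_k/2,\qquad e^{-\kappa\ell_k/4}\le\tau\,\omega(e^{-7\kappa M_k}).
\end{equation}
Put $R_k=\kappa\ell_k/2$. A word $w$ with $N_k\le|w|\le M_k$ is \emph{$k$-marked} if $1^{\ell_k}$ occurs within its first $|w|-N_k$ letters, and \emph{$k$-free} otherwise. Define
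\begin{align*}
p_2(w)&=\max\big(\{Z(w)\}\cup\{Z(x)-R_k:\ k\ge1,\ w=xy,\ y\text{ is $k$-free}\}\big),\\
p_1(w)&=\min\big(\{0\}\cup\{p_2(y)-R_k:\ k\ge1,\ w=xy,\ y\text{ is $k$-marked}\}\big),\\
u(w)&=\theta^{|w|}\big(e^{p_1(w)},e^{p_2(w)}\big),
\end{align*}
where the word $x$ may be empty.

\begin{lma}\label{check}
These vectors satisfy \eqref{U1} and \eqref{U2} with $a_0=a_1=0$.
\end{lma}

\begin{proof}
We use three observations.
\begin{enumerate}[(A)]
\item If $w$ is $k$-marked and $|w|<M_k$, then $iw$ and $wj$ are $k$-marked.
\item If $iw$ is $k$-marked and $w$ is not, then $p_2(iw)\ge R_k$. Indeed $iw=1^{\ell_k}y$ with $y$ $k$-free, so $p_2(iw)\ge\kappa\ell_k-R_k$.
\item If $|w|\le M_k$ and $w$ is not $k$-marked, then $p_1(w)\ge-R_k/2$. Indeed, by (A) any $k'$-marked suffix $y$ has $k'<k$. Hence $p_2(y)-R_{k'}\ge Z(y)-R_{k'}\ge-3\kappa M_{k-1}\ge-R_k/2$.
\end{enumerate}

To prove \eqref{U1} we first bound each term in the definition of $p_2(wj)$. Clearly $Z(wj)\le p_2(w)+\kappa$. Suppose that $w=xy$ and $yj$ is $k$-free. If $|y|\ge N_k$, then $y$ is $k$-free by (A), so $Z(x)-R_k\le p_2(w)$. If $|y|=N_k-1$ and $x=x'i$, then $iy$ is $k$-free, so $Z(x)-R_k\le p_2(w)+\kappa$. If $|y|=N_k-1$ and $x$ is empty, the term is $-R_k$, which is at most $p_1(w)$ by (C). The last case cannot occur when $wj$ is marked. Hence
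\begin{equation}\label{p2}
p_2(wj)\le\max\{p_2(w)+\kappa,\,p_1(w)\},\qquad p_2(wj)\le p_2(w)+\kappa\ \text{ if $wj$ is marked}.
\end{equation}

Next we show that $p_1(wj)\le p_1(w)+3\kappa$. We may assume that $p_1(w)=p_2(y)-R_k<0$ for a $k$-marked suffix $y$ of $w$. If $|y|<M_k$, then $yj$ is $k$-marked, and \eqref{p2} gives $p_1(wj)\le p_2(yj)-R_k\le p_1(w)+\kappa$. If $|y|=M_k$, write $y=iy'$. By (B) the word $y'$ is $k$-marked, and hence so is $y'j$. Therefore
\[
p_1(wj)\le p_2(y'j)-R_k\le p_2(y')+\kappa-R_k\le p_2(y)+3\kappa-R_k=p_1(w)+3\kappa.
\]
Together with \eqref{p2} and the choice of $\theta$, this proves \eqref{U1}.

For \eqref{U2}, note that $u(iw)=B_iu(w)$ unless $N_k\le|iw|\le M_k$ for some $k$. If $iw$ is $k$-free, then
\[
p_1(iw)=p_1(w),\qquad p_2(iw)=\max\{p_2(w)+\xi(i),-R_k\}.
\]
The error is then at most $\theta^{|w|}e^{-R_k}$, which by (C) is at most $e^{-R_k/2}\|u(w)\|$. If $iw$ is $k$-marked, then
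\[
p_1(iw)=\min\{p_1(w),p_2(iw)-R_k\},\qquad p_2(iw)=p_2(w)+\xi(i).
\]
By (B) there is no error unless $w$ is $k$-marked. In that case $p_1(w)\le p_2(w)-R_k$, so the error is at most $\theta^{|w|}e^{p_1(w)}\le e^{-R_k}\|u(w)\|$. Finally, $\|u(w)\|\ge\theta^{|w|}e^{Z(w)}\ge e^{-7\kappa M_k}$, so \eqref{params} gives $e^{-R_k/2}\le\tau\omega(\|u(w)\|)$.
\end{proof}

We can now prove our second theorem. By monotonicity, if $\omega$ is not H\"older then for every $\beta>0$
\begin{equation}\label{nonholder}
\liminf_{M\to\infty,\ M\in\N}\frac{-\log\omega(e^{-\beta M})}{M}=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{examples}(i) and (ii)]
Take $N_k=\lfloor M_k/(k+1)\rfloor$. We will choose the remaining parameters, and a mixing measure $m$ with $h>0$ and $m([1])\le\frac12$, so that \eqref{params} holds, $\ell_k/N_k\to0$, and almost surely for all large $k$
\begin{equation}\label{run}
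1^{\ell_k}\text{ occurs in }i_{M_k-2N_k+1}\dots i_{M_k-N_k}.
\end{equation}

Granting this, apply Lemmas \ref{realise} and \ref{check}. If $\tau$ is small in terms of $\kappa$ and $\omega$, the $S_i$ are diffeomorphisms of $\R^2$. The exponents are $\chi_1=-\log\theta$ and $\chi_2=\chi_1+\zeta$, where $\zeta=\kappa(2-3m([1]))>0$, and almost surely $Z(\ii|n)=-\zeta n+o(n)$. Write $p=\max\{p_1,p_2\}$, so that $-\log r_n=\chi_1n-p(\ii|n)$. For all $n$,
\[
-\zeta n+o(n)=Z(\ii|n)\le p(\ii|n)\le\max_{0\le j\le n}Z(\ii|j)=O(1).
\]
The word $\ii|N_k$ is $k$-free, so (C) gives $p(\ii|N_k)\ge-R_k/2=-o(N_k)$. On the other hand, by \eqref{run} every suffix of $\ii|M_k$ of length at least $2N_k$ is $k$-marked. Therefore
\[
p_1(\ii|M_k)\le p_2(\ii|M_k)\le\max_{M_k-2N_k<j\le M_k}Z(\ii|j)=-\zeta M_k+o(M_k).
\]
So $-\frac1n\log r_n$ has lower limit $\chi_1$ and upper limit $\chi_2$, and \eqref{osc} follows from \eqref{dims}.

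For (i), take $\kappa=1$ and $\ell_k=\lfloor8^{-k}N_k\rfloor$. By \eqref{nonholder} the $M_k$ can be chosen inductively so that \eqref{params} holds. Let $(L_j)_{j\in\Z}$ be independent random variables, each equal to $\ell_k$ with probability $2^{-k-1}/\ell_k$ for $k\ge1$, and to $0$ otherwise. Set $i_n=1$ if $j\le n<j+L_j$ for some $j$, and $i_n=0$ otherwise. Let $m$ be the law of $\ii$. Then $0<m([1])\le\mathbb E L_0=\frac12$. Being a non-trivial factor of an i.i.d.\ process, $m$ is mixing and has positive entropy. There are at least $N_k/2$ starting positions for the run in \eqref{run}, so \eqref{run} fails with probability at most
\[
\exp(-2^{-k-2}N_k/\ell_k)\le\exp(-4^{k-1}).
\]
The Borel-Cantelli lemma finishes this case.

For (ii), take $\kappa=8\gamma$ and $\ell_k=\lfloor\frac12\log_2M_k\rfloor$. Then $e^{-\kappa\ell_k/4}=O(M_k^{-\gamma/\log2})$, whereas $\omega(e^{-7\kappa M_k})\asymp M_k^{-\gamma}$. So \eqref{params} holds if $M_k$ grows fast enough. By considering disjoint blocks of length $\ell_k$, we see that \eqref{run} fails with probability at most $\exp(-M_k^{-1/2}\lfloor N_k/\ell_k\rfloor)$. If $M_k$ grows fast enough, this is summable and $\ell_k/N_k\to0$.
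\end{proof}

On the line, a close approach to a critical point takes the place of the long run.

\begin{proof}[Proof of Theorem \ref{examples}(iii)]
Put $M_0=R_0=\ell_0=0$. By \eqref{nonholder} we can choose integers $M_k$ such that
\[
R_k:=-\log\omega(e^{-4M_k})\le8^{-k}M_k,\qquad\ell_k:=\lfloor\log_2(4^{-k}M_k)\rfloor>M_{k-1},
\]
and such that $N_k:=\lfloor2^{-k}M_k\rfloor$ satisfies $N_k-\ell_k\ge2^{-k-1}M_k$. For $\ell_k\le\ell<\ell_{k+1}$ put $M(\ell)=M_k$ and $\phi(\ell)=3\ell+R_k-\log\tau$, and let $\phi(\infty)=\infty$. Both functions are non-decreasing. Let $\ell(w)$ be the number of leading $1$s of a finite or infinite word. Define $u(w)=e^{-3|w|+p(w)}$, where
\[
p(\emptyset)=0,\qquad p(1w)=p(w),\qquad p(0w)=\min\{p(w),\,|w|-M(\ell(w))\}-\phi(\ell(w)).
\]
Take $B_1=e^{-3}$, $a_1=0$, $B_0=0$ and $a_0(\ii)=e^{-3-\phi(\ell(\ii))}$.

Since $\ell(wj)\ge\ell(w)$, induction on $|w|$ gives $p(wj)\le p(w)+1$, and \eqref{U1} follows. Condition \eqref{U2} is trivial for $i=1$. For $i=0$ and $\ii\in[w]$, both $u(0w)$ and $a_0(\ii)u(w)$ lie between $0$ and $e^{-\phi(\ell(w))}u(w)$. If $w=1^n$, then $e^{-\phi(n)}\le\tau u(w)\le\tau\omega(u(w))$. Otherwise $\ell(\ii)=\ell(w)\in[\ell_k,\ell_{k+1})$ for some $k$, and the two numbers coincide unless $0\ge p(w)>|w|-M_k$. In that case $u(w)\ge e^{-4M_k}$, so $e^{-\phi(\ell(w))}\le\tau e^{-R_k}\le\tau\omega(u(w))$. Thus Lemma \ref{realise} applies.

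Let $m$ be the $(\frac12,\frac12)$ Bernoulli measure. As $R_k2^{-\ell_k}\le2^{1-k}$, the function $\phi(\ell(\ii))$ is integrable. For $n=\ell_k$, every proper suffix $w$ of $\ii|n$ has $M(\ell(w))\le M_{k-1}<n$. By the recursion and Birkhoff's theorem, along this subsequence
\[
-p(\ii|n)\le M_{k-1}+\sum_{j=1}^n\phi(\ell(\sigma^j\ii))=O(n).
\]
By \eqref{dims}, $\ud>0$ almost everywhere.

The number of occurrences of $01^{\ell_k}$ in $\ii|N_k$ has mean at least $2^{k-2}$. Occurrences at two different positions are either independent or incompatible, so the variance is at most the mean. By Chebyshev's inequality and the Borel-Cantelli lemma, there is almost surely an occurrence for all large $k$. Then $p(\ii|N_k)\le N_k-M_k$. Since $M_k/N_k\to\infty$, \eqref{dims} gives $\ld=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{horseshoe}]
Take the IFS of Theorem \ref{examples}(ii). Let $J_0=[\frac15,\frac25]$ and $J_1=[\frac35,\frac45]$, and let $\psi_i:J_i\to[0,1]$ be the increasing affine bijections. The maps $(x,z)\mapsto(B_ix+i\mathbf e,\psi_i(z))$ are orientation-preserving affine embeddings of the disjoint boxes $X\times J_i$, with disjoint images. By isotopy extension they are restrictions of a single compactly supported smooth diffeomorphism of $\R^3$, which does not depend on $\tau$. Add to it the terms $(\Psi_i(x),0)$, multiplied by fixed cut-off functions equal to $1$ near one box and $0$ near the other. For small $\tau$ the result is a $C^1$ diffeomorphism which equals $(S_i(x),\psi_i(z))$ on $X\times J_i$.

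Its maximal invariant set in the two boxes is $F\times C$, where $C$ is the attractor of $\{\psi_0^{-1},\psi_1^{-1}\}$. This set is uniformly hyperbolic with splitting $\R^2\oplus\R$, and the dynamics on it is conjugate to the full shift on two symbols. The measure of maximal entropy is $\mu\times\nu$, where $\nu(B(z,r))\asymp r^{\log2/\log5}$ for $z\in C$. By \eqref{osc}, its lower and upper local dimensions differ almost everywhere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ac} P. H. Algoet and T. M. Cover, \emph{A sandwich proof of the Shannon-McMillan-Breiman theorem}, Ann. Probab. 16 (1988), 899--909.

\bibitem{bbflx} S. Baker, A. Banaji, D.-J. Feng, C.-K. Lai and Y. Xiong, \emph{Distinct dimensions for attractors of bi-Lipschitz iterated function systems}, arXiv:2509.22084.

\bibitem{bk} B. B\'ar\'any and A. K\"aenm\"aki, \emph{Ledrappier-Young formula and exact dimensionality of self-affine measures}, Adv. Math. 318 (2017), 88--129.

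\bibitem{bps} L. Barreira, Y. Pesin and J. Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999), 755--783.

\bibitem{bochi} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002), 1667--1696.

\bibitem{bv} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017), 1413--1442.

\bibitem{brh} A. Brown and F. Rodriguez Hertz, \emph{Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures}, arXiv:2611.41798.

\bibitem{df} D. Dragi\v{c}evi\'c and G. Froyland, \emph{H\"older continuity of Oseledets splittings for semi-invertible operator cocycles}, Ergodic Theory Dynam. Systems 38 (2018), 961--981.

\bibitem{feng} D.-J. Feng, \emph{Dimension of invariant measures for affine iterated function systems}, Duke Math. J. 172 (2023), 701--774.

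\bibitem{fh} D.-J. Feng and H. Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. 62 (2009), 1435--1500.

\bibitem{flq} G. Froyland, S. Lloyd and A. Quas, \emph{Coherent structures and isolated spectrum for Perron-Frobenius cocycles}, Ergodic Theory Dynam. Systems 30 (2010), 729--756.

\bibitem{glaeser} G. Glaeser, \emph{\'Etude de quelques alg\`ebres tayloriennes}, J. Analyse Math. 6 (1958), 1--124.

\bibitem{jl} N. Jurga and L. D. Lee, \emph{Ledrappier-Young formulae for a family of nonlinear attractors}, arXiv:2012.03314.

\bibitem{ly} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, I and II}, Ann. of Math. 122 (1985), 509--574.

\bibitem{lptx} J. Li, W. Pan, Y. Tong and D. Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem{pw} Y. Pesin and H. Weiss, \emph{On the dimension of deterministic and random Cantor-like sets, symbolic dynamics, and the Eckmann-Ruelle conjecture}, Comm. Math. Phys. 182 (1996), 105--153.

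\bibitem{pugh} C. Pugh, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory}, Publ. Math. IH\'ES 59 (1984), 143--161.

\bibitem{ruelle} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979), 27--58.

\bibitem{stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{tong} Y. Tong, \emph{Ledrappier-Young entropy formula for $C^1$ diffeomorphisms with dominated splitting, Part 3: full formula with arbitrary multiplicities}, arXiv:2610.31086.

\end{thebibliography}

\end{document}
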